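\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\cokJ}{\operatorname{cok}J}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\title{A Lawson--Yau theorem for $\tmf$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $k\ge 0$, at least half of the homotopy spheres of dimension $192k+20$ admit no non-trivial smooth action of $SO(3)$, although all of them have vanishing $\alpha$-invariant and carry metrics of positive scalar curvature. The obstruction is the $\tmf$-Hurewicz image of the sphere. The proof combines the Weyl group of $SO(3)$ with the Real orientation of Lubin--Tate theory. We also restrict the possible actions of $SU(2)$.
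\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Adams \cite{Adams} proved that the Hurewicz homomorphism
$$ \pi_n^s \rightarrow \pi_n\KO $$
is non-zero for $n\equiv 1,2 \pmod 8$. In these dimensions, starting with $n=9$, there are therefore exotic spheres with non-trivial $\alpha$-invariant. They carry no metric of positive scalar curvature \cite{Hitchin}. Lawson and Yau \cite{LawsonYau} showed that an effective action of a non-abelian compact connected Lie group produces such a metric, and concluded that the only compact connected groups which act effectively on these spheres are tori.

This argument can go no further, because every homotopy sphere of dimension at least $5$ with $\alpha=0$ has a metric of positive scalar curvature \cite{Stolzpsc}. The Hurewicz image of $\tmf$ is much larger than that of $\KO$, which suggests the following.

\begin{question}\label{ques:main}
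Does the $\tmf$-Hurewicz image of a homotopy sphere obstruct non-abelian symmetry?
\end{question}

Let $n=192k+20$. A homotopy $n$-sphere $\Sigma$ has a unique stable framing, and $\Sigma\mapsto[\Sigma]$ is an isomorphism $\Theta_n\cong\pi_n^s$ \cite{KervaireMilnor}. The torsion subgroup of $\pi_n\tmf_{(2)}$ is $\ZZ/8$, generated by $\Delta^{8k}\bar\kappa$ \cite{Bauer}. We say that $\Sigma$ is \emph{of type $\bar\kappa$} if $[\Sigma]$ maps to a generator of this group. Behrens, Mahowald, and Quigley \cite{BMQ} proved that $\Delta^{8k}\bar\kappa$ is in the Hurewicz image for every $k\ge0$. So exactly half of the elements of $\Theta_{192k+20}$ are of type $\bar\kappa$.

Our main result answers Question~\ref{ques:main} affirmatively.

\begin{thm}\label{thm:main}
A homotopy sphere of type $\bar\kappa$ admits no non-trivial smooth action of $SO(3)$. More generally, no compact connected Lie group containing $O(2)$ acts smoothly and effectively on it.
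\end{thm}

There is no hypothesis on fixed points or on isotropy groups. Every compact connected simple Lie group of rank at least $2$ contains $SO(3)$ or $U(2)$, so we have the following.

\begin{cor}
In every dimension $192k+20$ there are exotic spheres of positive scalar curvature on which no compact connected simple Lie group acts smoothly and effectively, with the possible exception of $SU(2)$.
\end{cor}

For $SU(2)$ we have a partial result. Let $V$ be a real representation of $SU(2)$. Write its restriction to the maximal torus as $\RR^d\oplus\bigoplus_i L^{a_i}$, where $L$ is the standard character and $a_i>0$. Let $m_0$ be the number of odd $a_i$, and $m_1$ the number of $a_i\equiv 2\pmod 4$.

\begin{thm}\label{thm:SU2}
Suppose that $SU(2)$ acts smoothly and non-trivially on a homotopy sphere of type $\bar\kappa$, and that $V$ is the tangent representation at a fixed point. Then $m_0\equiv0\pmod 4$ and $m_1$ is odd. In particular, $V$ has no invariant complex structure, and there is no non-trivial semifree action.
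\end{thm}

\begin{rmk}
These results fall short of a full analog of the Lawson--Yau theorem. We do not exclude effective $SU(2)$-actions without fixed points, or those with $4\mid m_0$ and $m_1$ odd. Nor do we answer the question of W.-C. and W.-Y. Hsiang whether every exotic sphere admits a circle action (see \cite{KQW}).
\end{rmk}

We will deduce Theorem~\ref{thm:main} from a vanishing theorem for $O(2)$. An even-dimensional stable class $y$ has an invariant $f(y)$ in the second cohomology of the height $2$ Morava stabilizer group (Section~\ref{sec:prelim}). This is a $K(2)$-local form of the $f$-invariant of Laures \cite{Laures}. Let $y(\Sigma)$ denote the $2$-primary $\cokJ$ component of the normal invariant of $\Sigma$ (Section~\ref{sec:borel}).

\begin{thm}\label{thm:O2}
Let $O(2)$ act smoothly on a homotopy sphere $\Sigma$ of even dimension $n\ge 6$, with $SO(2)$ acting non-trivially. Suppose that a reflection has non-empty fixed set of codimension $c$, where
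$$ 2c\equiv n+4 \pmod 8. $$
Then $f(y(\Sigma))=0$.
\end{thm}

The strategy is as follows. An action forces $y(\Sigma)$ to extend over a Thom spectrum on $BO(2)$. Let the Weyl group act simultaneously on $BSO(2)$ and on Lubin--Tate theory. The extension then yields a class $Z$ in the first cohomology of the stabilizer group, and a $d_3$-differential shows that $v_1Z=0$. On the sphere itself this equation has non-zero solutions, because $v_2$ is invariant modulo $(2,v_1)$, and $\bar\kappa$ is one of them. On the Thom spectrum there are no invariants modulo $(2,v_1)$, so $Z=0$.

The idea of obstructing an action by extending the Pontryagin--Thom invariant over a Thom space is due to Schultz \cite{Schultz}. Its relation to Mahowald invariants was developed by Stolz \cite{Stolzinv} and by Botvinnik and Quigley \cite{BotvinnikQuigley}. The closest recent work is that of Kuhn, Quigley, and Wang \cite{KQW}, who treat cyclic groups of odd prime order; our Proposition~\ref{prop:extend} is a $2$-primary analog of their Theorem~A. They use their obstruction to restrict the dimension of the fixed set. The new point here is an obstruction which applies to all weights of the circle at once.

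\subsection*{Conventions}

\begin{itemize}
\item $\Sph$ is the $2$-complete sphere spectrum, and $\pi^0(Y)=[Y,\Sph]$.
\item Actions on spectra are Borel actions. The letter $T$ denotes a circle, and $BG^V$ is the Thom spectrum of a representation $V$ of $G$.
\item For a $G$-space $M$, we write $\td M$ for the fiber of $\Sigma^\infty_+M\rightarrow S^0$. If $M$ is a homology $n$-sphere, the underlying spectrum of $\td M$ is $S^n$.
\item We use Smith theory and Borel's formula freely \cite{tomDieck}. The empty set has dimension $-1$.
\end{itemize}

\subsection*{Outline of paper}

In Section~\ref{sec:prelim} we collect facts about Lubin--Tate theory and show that spheres of type $\bar\kappa$ have non-zero $f$-invariant. In Section~\ref{sec:borel} we convert group actions into cohomotopy classes. Theorems~\ref{thm:O2} and \ref{thm:main} are proved in Section~\ref{sec:vanishing}, and Theorem~\ref{thm:SU2} in Section~\ref{sec:SU2}.

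\section{Preliminaries}\label{sec:prelim}

\subsection*{Lubin--Tate theory}

Let $E$ be the Lubin--Tate spectrum of the supersingular elliptic curve over $\FF_4$, so that
$$ E_*=W(\FF_4)\ps{u_1}[u^{\pm1}],\qquad |u|=2,\qquad v_1=u_1u. $$
Put $\mf=(2,u_1)$, $R=\FF_4\ps{u_1}$, and $K=\FF_4\ls{u_1}$. Let $\Gamma$ be the automorphism group of the formal group over $\FF_4$, \emph{regarded as a discrete group}. It acts on $E$ by $E_\infty$-ring maps.

The center $\ZZ_2^\times$ of $\Gamma$ acts trivially on $E_0$ and on $E_*/2$. It acts on $E^0(BT)=E_0\ps{x}$ through the substitutions $x\mapsto[a](x)$. Its subgroup $C=\{\pm1\}$ acts on $E_{2i}$ by $(-1)^i$.

We recall three known results.

\begin{thm}[Hahn--Shi \cite{HahnShi}]\label{thm:HS}
The $C$-spectrum $E$ is Real oriented, and every element of $E_{2i}$ lifts to an equivariant class of degree $i(1+\sigma)$, where $\sigma$ is the sign representation. The homotopy fixed point spectral sequence has
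$$ H^*(C;E_*)=E_0[u^{\pm2},a]/(2a),\qquad d_3(u^2)=u_1a^3, $$
where $a\in H^1(C;E_2)$ and the elements of $E_0$ are permanent cycles.
\end{thm}

In particular, if $n\equiv4\pmod 8$, then
\begin{equation}\label{eq:d3}
d_3: E_{n+2}/2=H^1(C;E_{n+2})\longrightarrow H^4(C;E_{n+4})=E_{n+4}/2
\end{equation}
is multiplication by $v_1$.

The next statement is part of the computation of $\operatorname{Ext}^0(M_1^1)$, combined with Morava's change of rings theorem.

\begin{thm}[Miller--Ravenel--Wilson {\cite[Thm.~5.3]{MRW}}]\label{thm:MRW}
We have $H^0(\Gamma;E_*/2)=\FF_4[v_1]$. If $t\equiv4\pmod 8$, no unit of degree $6t$ in $E_*$ is $\Gamma$-invariant modulo $(2,v_1^7)$.
\end{thm}

Finally, let $G_{24}\subset\Gamma$ be the automorphism group of the curve. There are ring maps $\tmf\rightarrow E^{hG_{24}}\rightarrow E^{hC}$. The element $\bar\kappa$ is detected in $H^4(G_{24};E_{24})$ by a class which is invertible in Tate cohomology (see \cite{Bauer}, \cite[Sec.~2]{BobkovaGoerss}). Restricting to $C$ gives the following; compare \cite{MahowaldRezk}.

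\begin{prop}\label{prop:kappabar}
The image of $\Delta^{8k}\bar\kappa$ in $\pi_*E^{hC}$ is detected by a generator of the $R$-module $H^4(C;E_{192k+24})$.
\end{prop}

We will also use the following observation repeatedly.

\begin{lem}\label{lem:constant}
Fix a formal group law of finite height over a field $\Bbbk$ of characteristic $2$. If $\phi\in \Bbbk\ls{x}$ satisfies $\phi([a](x))=\phi(x)$ for all $a\in\ZZ_2^\times$, then $\phi$ is constant.
\end{lem}

\begin{proof}
Suppose not. After replacing $\phi$ by $1/\phi$ or $\phi-\phi(0)$, we may assume that $\phi$ has positive order. Then $\Bbbk\ls{x}$ is a finite extension of $\Bbbk\ls{\phi}$. But the $[a]$ give infinitely many distinct automorphisms of this extension.
\end{proof}

\subsection*{The $f$-invariant}

Let $n>0$ be even. An element $y\in\pi_n\Sph$ maps to zero in $E_n$. Its image in $\pi_nE^{h\Gamma}$ therefore determines a class
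$$ f(y)\in H^2(\Gamma;E_{n+2}). $$

\begin{lem}\label{lem:fnonzero}
If $y\in\pi_{192k+20}\Sph$ maps to an odd multiple of $\Delta^{8k}\bar\kappa$, then $f(y)\ne0$ and $\eta y\ne0$.
\end{lem}

\begin{proof}
The second claim holds because $\eta\Delta^{8k}\bar\kappa\ne0$ in $\pi_*\tmf$ \cite{Bauer}.

Put $n=192k+20$. If $f(y)=0$, then $y$ is represented by a class in $H^4(\Gamma;E_{n+4})$. Its restriction to the central subgroup $C$ is a $\Gamma$-invariant element of $E_{n+4}/2$, and so is divisible by $v_1$ by Theorem~\ref{thm:MRW}. By Proposition~\ref{prop:kappabar}, this restriction is a generator modulo the image of $d_3$. This contradicts (\ref{eq:d3}).
\end{proof}

\section{Extending the class of a homotopy sphere}\label{sec:borel}

We use Sullivan's $2$-local splittings of spaces
$$ SG\simeq J\times\cokJ,\qquad G/O\simeq BSO\times\cokJ, $$
in which $\cokJ\rightarrow G/O$ factors through $SG$ \cite[V.4]{May}. Let $\rho$ be the composite $G/O\rightarrow\cokJ\rightarrow SG$. We define $y(\Sigma)\in\pi_n\Sph$ to be the image under $\rho$ of the normal invariant of $\Sigma\rightarrow S^n$. If $n\equiv4\pmod 8$, then $\pi_nJ=0$, and $y(\Sigma)$ is the $2$-primary part of $[\Sigma]$ up to sign.

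\begin{prop}\label{prop:extend}
Let a compact Lie group $H$ act smoothly on a homotopy sphere $\Sigma$ of even dimension $n\ge6$. Suppose that there is a fixed point, or that $H=O(2)$. Then there is a class
$$ X\in\pi^0(\td\Sigma_{hH}) $$
whose restriction to $\td\Sigma\simeq S^n$ is $y(\Sigma)$.
\end{prop}

We first treat actions which can be compared with a linear one.

\begin{lem}\label{lem:linear}
The conclusion of Proposition~\ref{prop:extend} holds for any $H$ for which there is an $(n+1)$-dimensional representation $W$ and an equivariant map $\Sigma\rightarrow S(W)$ of odd degree.
\end{lem}

\begin{proof}
Let $\tau$ be the vertical tangent bundle of $\Sigma_{hH}\rightarrow BH$. Choose an invariant metric. The collapse maps $\Sigma\rightarrow S^{T_p\Sigma}$, for $p\in\Sigma$, identify the stable spherical fibration of $\tau$ with the pullback of the fibration over $BH$ with fiber $\td\Sigma$. The given map, divided by its degree, identifies the latter $2$-locally with the spherical fibration of $W-\RR$.

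We obtain a $2$-local fiber homotopy trivialization of $\tau+\RR-W$, that is, a map $\Sigma_{hH}\rightarrow(G/O)_{(2)}$. On the fiber $\Sigma$ this is the usual construction of the normal invariant, up to sign. Composing with $\rho$ gives a map $\Sigma^\infty_+\Sigma_{hH}\rightarrow\Sph$, which we restrict to $\td\Sigma_{hH}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extend}]
If $p$ is a fixed point, apply Lemma~\ref{lem:linear} to the collapse map at $p$.

Suppose that $H=O(2)$ acts without fixed points, and let $T=SO(2)$. The set $\Sigma^T$ is non-empty since $\chi(\Sigma)=2$. It is a homology sphere of some dimension $d$, on which the reflections act freely. Write the tangent representation of $T$ at a point of $\Sigma^T$ as $\RR^d\oplus V_0$. Extend $V_0$ to $O(2)$, and put
$$ W=V_0\oplus(d+1)\det. $$

Let $D_i$ be generated by $C_{2^i}\subset T$ and a fixed reflection. Every finite $2$-subgroup of $O(2)$ is conjugate to some $C_{2^i}$ or $D_i$. We claim that its fixed sets in $\Sigma$ and in $S(W)$ have the same dimension. This is clear for $C_{2^i}$. For large $i$ we have $\Sigma^{C_{2^i}}=\Sigma^T$, so both fixed sets of $D_i$ are empty. For either sphere, Borel's formula for the four-group $D_{i+1}/C_{2^i}$ relates the dimensions $n(-)$ of the fixed sets by
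$$ n(C_{2^i})+2n(D_{i+1})=n(C_{2^{i+1}})+2n(D_i). $$
The claim follows by descending induction on $i$.

Consequently there is no obstruction to building a $D_i$-map $\Sigma\rightarrow S(W)$ cell by cell. Take $i$ large. On $C_{2^i}$-fixed sets this is a map between mod $2$ homology $d$-spheres which commutes with free involutions, so it has odd degree there. A $C_2$-map between mod $2$ homology spheres of equal dimension, whose fixed sets also have equal dimension, has the same degree modulo $2$ as its restriction to fixed sets. Applying this along the chain of subgroups of $C_{2^i}$ shows that $\Sigma\rightarrow S(W)$ has odd degree.

By Lemma~\ref{lem:linear}, the extensions of $y(\Sigma)$ form a non-empty closed subset of the profinite group $\pi^0(\td\Sigma_{hD_i})$ for every $i$. By compactness there is a compatible sequence of extensions. The map $\varinjlim_i\td\Sigma_{hD_i}\rightarrow\td\Sigma_{hO(2)}$ is a mod $2$ homology equivalence of connective spectra, so this sequence lifts to $\pi^0(\td\Sigma_{hO(2)})$.
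\end{proof}

\section{Vanishing of the $f$-invariant}\label{sec:vanishing}

\subsection*{The class $Z$}

Call a spectrum $A$ with an action of $\Gamma\times C_2$ \emph{signed} if its homotopy is concentrated in even degrees, has no $2$-torsion, and the generator of $C_2$ acts on $\pi_{2i}A$ by $(-1)^i$. Write $\bar A_{2i}=\pi_{2i}A/2$. The $C_2$-homotopy fixed point spectral sequence then gives a $\Gamma$-equivariant map
$$ d_3:\bar A_2=H^1(C_2;\pi_2A)\longrightarrow H^4(C_2;\pi_4A)=\bar A_4. $$

Suppose that $X\in\pi_0A^{h(\Gamma\times C_2)}$ maps to zero in $\pi_0A$. Then $X$ lifts uniquely to $\pi_0(\tau_{\ge2}A)^{h(\Gamma\times C_2)}$, and so determines a class
$$ Z(X)\in H^2(\Gamma\times C_2;\pi_2A)\cong H^1(\Gamma;\bar A_2). $$
The isomorphism holds because $H^0(C_2;\pi_2A)=H^2(C_2;\pi_2A)=0$. This construction is natural in $A$.

\begin{lem}\label{lem:d3Z}
We have $d_3Z(X)=0$ in $H^1(\Gamma;\bar A_4)$.
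\end{lem}

\begin{proof}
The first $k$-invariant of $\tau_{\ge2}A$ gives a $\Gamma$-map
$$ P:=(\Sigma^2H\pi_2A)^{hC_2}\longrightarrow Q:=\tau_{\le1}\big((\Sigma^5H\pi_4A)^{hC_2}\big) $$
which is $d_3$ on $\pi_1$. Both spectra are $1$-truncated and have $\pi_0=0$. Hence $\pi_0P^{h\Gamma}\rightarrow\pi_0Q^{h\Gamma}$ is the map $H^1(\Gamma;\bar A_2)\rightarrow H^1(\Gamma;\bar A_4)$ induced by $d_3$. It annihilates $Z(X)$, because this class lifts to $\tau_{\ge2}A$.
\end{proof}

For a spectrum $Y$ with $C_2$-action, let $A(Y)$ be the function spectrum $F(Y,E)$. Here $\Gamma$ acts on $E$, and $C_2$ acts both on $Y$ and, through $C\subset\Gamma$, on $E$. These actions commute because $C$ is central. The unit map $\Sph\rightarrow E$ carries an element of $\pi^0(Y_{hC_2})$ to an element of $\pi_0A(Y)^{h(\Gamma\times C_2)}$, which we denote by the same letter.

\subsection*{The cohomology of the Borel construction}

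\begin{lem}\label{lem:thom}
Let $T$ act smoothly and non-trivially on a homotopy sphere $\Sigma$ of even dimension $n$, and let $d=\dim\Sigma^T$. Then $M^*=E^*(\td\Sigma_{hT})$ is free of rank one over $E^*\ps{x}$. Restriction to $\Sigma^T$ identifies it with the multiples of a series $e\in E_0\ps{x}$ in $E^*(S^d\wedge BT_+)$, where
$$ e(0)=0,\qquad e\not\equiv0\pmod{\mf}. $$
The groups $M^0$ and $M^*/\mf$ contain no non-zero $\Gamma$-invariants.
\end{lem}

\begin{proof}
Freeness follows from the Atiyah--Hirzebruch spectral sequence. Let $e$ be the image of a generator. We have $e(0)=0$ because $d<n$. The space $\Sigma/\Sigma^T$ is built from finitely many $T$-cells with finite isotropy, so its reduced Borel $E$-cohomology is finitely generated over $E^*$. Hence so is $E^*\ps{x}/(e)$, and $e\not\equiv0\pmod\mf$.

Each graded piece of $M^*/\mf$ thus embeds in $x\FF_4\ps{x}$, compatibly with the action of the center of $\Gamma$. By Lemma~\ref{lem:constant}, the center fixes no non-zero element of it. The center acts $E_0$-linearly, so the same holds for all $\mf$-adic filtration quotients of $M^0$, and hence for $M^0$.
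\end{proof}

\begin{prop}\label{prop:key}
Let $O(2)$ act smoothly on a homotopy sphere $\Sigma$ of even dimension $n$, with $T=SO(2)$ acting non-trivially. Suppose that a reflection has non-empty fixed set of codimension $c$, with $2c\equiv n+4\pmod8$. Then $A=A(\td\Sigma_{hT})$ is signed, and $Z(X)=0$ for all $X\in\pi^0(\td\Sigma_{hO(2)})$.
\end{prop}

\begin{proof}
The group $O(2)/T$ acts on $BT=\mathbb{CP}^\infty$ by complex conjugation. By Theorem~\ref{thm:HS}, the $C_2$-spectrum $A(BT_+)$ is a product of copies of $E$ indexed by the powers of a Real orientation. So $C_2$ acts trivially on $E_0\ps{x}$, and every element of this ring is a permanent cycle.

It follows that $C_2$ acts on $\pi_{2i}A$ by a linear involution of a free $E_0\ps{x}$-module of rank one, that is, by a sign. On the bottom cell this sign is $(-1)^{n/2+i+c}=(-1)^i$. Thus $A$ is signed. The image of $X$ in $\pi_0A$ is $\Gamma$-invariant, hence zero by Lemma~\ref{lem:thom}, so $Z(X)$ is defined.

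It also follows that $d_3:\bar A_2\rightarrow\bar A_4$ is $R\ps{x}$-linear. Hence it is multiplication by $\phi(x)u$ for some $\phi\in R\ps{x}$. Since $d_3$ commutes with the center of $\Gamma$, Lemma~\ref{lem:constant} over $K$ shows that $\phi$ is constant.

We may therefore compute $\phi$ on the bottom cell. Collapsing at a fixed point of the reflection identifies the $C_2$-spectrum $\td\Sigma$ with $S^{c(1+\sigma)+n-2c}$. Using the equivariant lift of $u^c$, we find
$$ A(\td\Sigma)\simeq F(S^{n-2c},E) $$
as $E$-modules with $C_2$-action. Since $n-2c\equiv4\pmod8$, it follows from (\ref{eq:d3}) that $\phi$ is a unit multiple of $u_1$.

We now have a short exact sequence of $\Gamma$-modules
\begin{equation}\label{eq:ses}
0\rightarrow\bar A_2\xrightarrow{d_3}\bar A_4\rightarrow\pi_4A/\mf\rightarrow0.
\end{equation}
The last term has no invariants by Lemma~\ref{lem:thom}, so $d_3$ is injective on $H^1(\Gamma;-)$. Lemma~\ref{lem:d3Z} gives $Z(X)=0$.
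\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:O2}]
Take $X$ as in Proposition~\ref{prop:extend}. Then $f(y(\Sigma))$ is obtained from $Z(X)\in H^2(\Gamma\times C_2;\pi_2A)$ by restricting to $\Gamma$ and to the bottom cell. It vanishes by Proposition~\ref{prop:key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Sigma$ be of type $\bar\kappa$, and suppose that a compact connected group containing $O(2)$ acts effectively on it. Let $r\in O(2)$ be a reflection. As an involution in a compact connected group, $r$ lies in some circle $T'$.

Let $V=\RR^d\oplus\bigoplus L^{a_i}$ be the tangent representation at a fixed point of $T'$. The fixed set of $r$ has codimension $c=2\cdot\#\{i: a_i\text{ odd}\}$. By Proposition~\ref{prop:extend}, $y(\Sigma)$ extends over $(BT')^V$, whose second cell is attached by $(\sum a_i)\eta$. Since $\eta\, y(\Sigma)\neq0$ by Lemma~\ref{lem:fnonzero}, the sum $\sum a_i$ is even. Thus $c\equiv0\pmod4$.

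As $n\equiv4\pmod8$, Theorem~\ref{thm:O2} gives $f(y(\Sigma))=0$. This contradicts Lemma~\ref{lem:fnonzero}. Finally, $SO(3)$ contains $O(2)$, and every non-trivial action of $SO(3)$ is effective.
\end{proof}

\section{Actions of $SU(2)$}\label{sec:SU2}

The Weyl group of $SU(2)$ does not lift to a subgroup, and as a result $d_3$ need not be linear over the cohomology of the base. We will use Lin's theorem to pass to the quotient $SO(3)$.

Let $\Sigma$ and $V$ be as in Theorem~\ref{thm:SU2}, with $n=192k+20$. Let $T$ be the maximal torus and $N$ its normalizer. Proposition~\ref{prop:extend} gives $X\in\pi^0(Y)$, where $Y=BSU(2)^V$. Give $Y$ the trivial $C_2$-action, and give $Y_T=BT^V$ the action of $N/T$. The map $Y_T\rightarrow Y$ is equivariant. Both $A(Y_T)$ and $A(Y)$ are signed: the diagonal action on $E_0\ps{x}$ is again trivial, and $\pi_*A(Y)$ injects into $\pi_*A(Y_T)$.

Put $z=x\cdot[-1](x)$. Using Lemma~\ref{lem:thom} and powers of $u$, we identify
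$$ \bar A_{2i}(Y)=eR\ps{z}\ \subset\ \bar A_{2i}(Y_T)=eR\ps{x}\ \subset\ K\ls{x}, $$
where $e$ is a unit multiple of $\prod_j[a_j](x)$. The resulting action of $\Gamma$ on $K\ls{x}$ depends on $i$, but the center always acts by substitution. Writing $\nu_j$ for the $2$-adic valuation of $a_j$, we have
\begin{equation}\label{eq:orders}
\begin{split}
\ell:=\operatorname{ord}_x(e)&=\textstyle\sum_j 2^{\nu_j}\equiv m_0+2m_1\pmod 4,\\
\operatorname{ord}_x(e\bmod u_1)&=\textstyle\sum_j 4^{\nu_j}\equiv m_0\pmod 4.
\end{split}
\end{equation}

Let $Z$ be a cocycle with values in $eR\ps{z}$ which represents $Z(X)$, and let $\delta$ denote the coboundary for $\Gamma$. By Lemma~\ref{lem:d3Z},
$$ d_3Z=\delta g\qquad\text{for some } g\in eR\ps{z}. $$
On the bottom cell this reads $v_1Z_0=\delta g_0$, with $g_0\in E_{n+4}/2$. By Lemma~\ref{lem:fnonzero}, $Z_0$ is not a coboundary. Therefore $g_0$ is a unit.

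\subsection*{The $d_3$-differential}

Let $\partial$ be the invariant derivation of the formal group, normalized by $(\partial x)(0)=1$. It is $\Gamma$-equivariant as an operator which raises homotopy degree by $2$.

\begin{lem}\label{lem:D}
The map $d_3:\bar A_2(Y)\rightarrow\bar A_4(Y)$ is the restriction of a $\Gamma$-equivariant operator
$$ D=h\partial+\epsilon $$
on $K\ls{x}$, where $h\in\FF_4^\times$ and $\epsilon\in u_1R$. If $4\mid\ell$, then $\epsilon=u_1$.
\end{lem}

\begin{proof}
On $E^0(BSU(2))=E_0\ps{z}$, the differential $d_3$ is an $E_0$-linear derivation. Modulo $\mf$ we have $z=x^2+\gamma x^5+\cdots$ with $\gamma\ne0$, so $\partial z\not\equiv0\pmod{u_1}$. By the Leibniz rule, $d_3=h\partial+\epsilon$ on $eR\ps{z}$ for unique $h,\epsilon\in K\ls{x}$, where $h=d_3(z)/\partial z$.

By uniqueness $D$ is $\Gamma$-equivariant, and by Lemma~\ref{lem:constant} the series $h$ and $\epsilon$ are constant. Since $h\,\partial z\in R\ps{x}$, we have $h\in R$. As $h$ is $\Gamma$-invariant of degree $0$, it lies in $\FF_4$.

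The series $e$ is fixed by $x\mapsto[-1](x)$, so it lies in $K\ps{z}$, where it has order $\ell/2$. Write $z=x^2(1+\beta x+\cdots)$, so that $\beta\in u_1R$. Evaluating $d_3(e)/e$ at $x=0$ and using (\ref{eq:d3}) gives
$$ u_1=h\cdot(\ell/2)\beta+\epsilon. $$
This proves the claims about $\epsilon$. If $h$ were zero, then $d_3$ would be multiplication by $v_1$. The argument using (\ref{eq:ses}) would then give $Z(X)=0$, which is false.
\end{proof}

\begin{lem}\label{lem:m0}
We have $m_0\equiv0\pmod4$.
\end{lem}

\begin{proof}
Consider $d_3g\in H^7(C_2;\pi_6A(Y))=eR\ps{z}$. It is $\Gamma$-invariant, because $\delta d_3g=d_3d_3Z=0$. So it is zero by Lemma~\ref{lem:constant}.

Multiplication by $a^3u^{-2}$ identifies $H^1(C_2;\pi_2A(Y))$ with $H^4(C_2;\pi_4A(Y))$, and it commutes with $d_3$ modulo $u_1$. Lemma~\ref{lem:D} therefore gives $\partial g\equiv0\pmod{u_1}$. Hence the reduction of $g$, as an element of $\FF_4\ps{z}$, has even order in $z$. Since $g/e$ is a unit, the result follows from (\ref{eq:orders}).
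\end{proof}

\subsection*{Passing to $SO(3)$}

For the rest of the section \emph{we assume that $m_1$ is even}. Then $\ell$ is a positive multiple of $4$. Let $V'$ be the subspace of $V$ fixed by the center $\mu_2$ of $SU(2)$. It is a representation of $SO(3)$ of dimension $n'=n-2m_0\equiv4\pmod8$. All involutions of $SO(3)$ are conjugate, and each fixes a subspace of $V'$ of codimension $2m_1\equiv0\pmod 4$.

\begin{lem}\label{lem:Lin}
We have $Z=\delta F$, where $F\in eR\ls{x}$ if the action on $V'$ is non-trivial, and $F\in R\ls{x}+K$ if it is trivial.
\end{lem}

\begin{proof}
All Tate constructions in this proof are $2$-completed. For a bounded below $T$-spectrum $B$, we have $B^{tT}\simeq(B^{t\mu_2})^{hT/\mu_2}$ \cite[Lem.~II.4.2]{NikolausScholze}. Lin's theorem \cite{Lin} says that $\Sph\simeq\Sph^{t\mu_2}$. Hence the right-hand map in
$$ F(S^V,\Sph)^{hT}\longrightarrow F(S^{V'},\Sph)^{tT}\longleftarrow F(S^{V'},\Sph)^{hT/\mu_2} $$
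is an equivalence. Both maps are $N/T$-equivariant, and $N/\mu_2=O(2)$. So there is a class $X'\in\pi^0(BO(2)^{V'})$ with the same image as $X$ in the $N/T$-homotopy fixed points of the middle term.

The spectrum $A^t=F(S^{V'},E)^{tT}$ is signed, and $\bar A^t_2=eR\ls{x}$, since each odd weight contributes to $e$ a unit multiple of $x$. By naturality, $Z(X)$ and $Z(X')$ have the same image in $H^1(\Gamma;eR\ls{x})$. If $V'$ is non-trivial, then $Z(X')=0$ by Proposition~\ref{prop:key}.

If $V'$ is trivial, put $\bar T=T/\mu_2$. There is a $C_2$-equivariant splitting
$$ S^{n'}\wedge B\bar T_+\simeq S^{n'}\vee B\bar T^{L\oplus\RR^{n'}}. $$
The second component of $Z(X')$ vanishes by Proposition~\ref{prop:key}, applied in dimension $n'+2$ with $c=1$. The first is killed by $v_1$, by Lemma~\ref{lem:d3Z} and (\ref{eq:d3}). It is therefore the coboundary of an element of $K$.
\end{proof}

\begin{lem}\label{lem:thin}
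We have $Z=\delta F$ for some $F\in x^{-2}eR\ps{x}$.
\end{lem}

\begin{proof}
Take $F$ as in Lemma~\ref{lem:Lin}. Then $DF-g$ is $\Gamma$-invariant, so it is a constant $\lambda\in K$.

Suppose that $V'$ is non-trivial. The operator $D$ preserves $eR\ls{x}$, because $\partial[a](x)=0$ for even $a$. So $\lambda\in eR\ls{x}$. But $e$ is divisible by $[2](x)/x^2$, a prime element of $R\ps{x}$ which divides neither $x$ nor $u_1$. Hence $\lambda=0$. If $V'$ is trivial, we subtract the invariant $\lambda/v_1$ from $F$. In either case we now have $DF=g$ and $\delta F=Z$, and both of these vanish modulo $x^\ell$.

Over an algebraic closure of $K$, choose a coordinate $\xi$ for which the formal group is multiplicative. Then $\partial$ is a constant multiple of $(1+\xi)\,d/d\xi$. Write
$$ F=F_0+(1+\xi)F_1, $$
where $F_0$ and $F_1$ are Laurent series in $\xi^2$. The operator $D$ preserves this decomposition and multiplies $F_0$ by $u_1$. So $F_0\equiv0\pmod{\xi^\ell}$, and $(1+\xi)F_1$ is invariant modulo $\xi^\ell$ under the center.

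Suppose that $F_1\neq0$ has order $2s$. The automorphism $[5]$ multiplies $1+\xi$ by $1+\xi^4$, and sends $\xi^2$ to $\xi^2+\xi^8+\cdots$. It therefore changes $(1+\xi)F_1$ by a series of order exactly $2s+4$, so $2s\ge\ell-4$. The automorphism $[-1]$ divides both $1+\xi$ and $\xi^2$ by $1+\xi^2$. If $s$ is even, it changes $(1+\xi)F_1$ by a series of order exactly $2s+2$. This excludes $2s=\ell-4$. We conclude that $F\in x^{\ell-2}K\ps{x}$.

If $V'$ is trivial, then $F$ has zero constant term because $\ell\ge4$, and so $F\in R\ls{x}=eR\ls{x}$. Thus in both cases
$$ F\in eR\ls{x}\cap x^{\ell-2}K\ps{x}=x^{-2}eR\ps{x}. \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SU2}]
By Lemma~\ref{lem:m0}, it remains to contradict the assumption that $m_1$ is even. By Lemma~\ref{lem:thin}, the class of $Z_0$ is the image under a connecting homomorphism of an invariant element of
$$ x^{-2}eR\ps{x}/eR\ps{x}. $$
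This quotient is the mod $2$ $E$-cohomology of the bottom two cells of $BT^{V-2L}$. Their attaching map is $(m_0-2)\eta=0$, so it is $E_{n-2}/2\oplus E_n/2$ as a $\Gamma$-module. By Theorem~\ref{thm:MRW}, each of its invariants is $v_1^{n/2-1}$ times an invariant.

Hence $Z_0=v_1^{n/2-1}Z_0'+\delta b$ for some cocycle $Z_0'$ and some $b\in E_{n+2}/2$. Then $g_0+v_1b$ is a unit of degree $n+4=6(32k+4)$ which is invariant modulo $(2,v_1^{n/2})$. Since $n/2\ge10$, this contradicts Theorem~\ref{thm:MRW}.

For the last assertions, note that the odd-dimensional irreducible summands of a complex $V$ occur with even multiplicity, so $m_1$ is even. A non-trivial semifree action has a fixed point because $\Sigma^T\ne\emptyset$, and it has $m_1=0$.
\end{proof}

\end{document}
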